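# Exact Matching is in quasi-NC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Exact Matching asks whether a graph with red and blue edges has a perfect matching with exactly $k$ red edges. We solve it on general graphs in deterministic time $\exp((\log n)^{O(1)})$ and show that the decision problem is in quasi-NC. The same holds for exact-weight linear matroid intersection and parity with polynomially bounded weights. These results follow from an explicit quasi-polynomial hitting set for sums of polynomially many read-once Pfaffians.

## 1. Introduction

Papadimitriou and Yannakakis [PY] posed Exact Matching in 1982. Mulmuley, Vazirani and Vazirani [MVV] placed it in RNC, and Camerini, Galbiati and Maffioli [CGM] gave randomized algorithms for its linear matroid versions. Derandomizing it is a long-standing problem, and it is now used as a hardness benchmark. For example, Csáji, Király, Takazawa and Yokoi [CKTY] find popular maximum-weight matchings in polynomial time, and show that the one-sided near-maximum-weight version is at least as hard as Exact Matching.

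### Previous results

- For general graphs, the best deterministic bound is $\exp(\exp(O(\sqrt{\log n}\,\log\log n)))$, due to Goel [Go]. It applies the Kabanets–Impagliazzo generator to the lower bounds for the permanent announced in November 2026. Before those bounds, no $2^{o(n)}$ algorithm was known.
- A preprint of Du [Du] claims polynomial time for bipartite graphs. It does not treat general graphs, and we do not use it.
- Without the exact constraint, quasi-NC algorithms are known for bipartite matching [FGT], linear matroid intersection [GT] and general matching [ST]. Bipartite matching and the decision version of linear matroid intersection are now in NC [CGGRT].
- Identity testing for a sum of two explicitly given read-once determinants is in P [CGGR].

### New results

**Theorem 1.** Let an $n$-vertex graph, edge weights in $\{0,\dots,W\}$ with $W\ge1$, and an integer $k$ be given. The existence of a perfect matching of weight exactly $k$ can be decided by uniform Boolean circuits of size $\exp((\log nW)^{O(1)})$ and depth $(\log nW)^{O(1)}$. Such a matching can be found in deterministic time $\exp((\log nW)^{O(1)})$.

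Write $v\wedge v'=vv'^{\top}-v'v^{\top}$. A *read-once Pfaffian* over a field $\mathbb F$ is a polynomial
$$\operatorname{Pf}\Big(A_0+\sum_{i=1}^N x_i\,v_i\wedge v_i'\Big),$$
where $A_0$ is a constant alternating matrix of any even order and $v_i,v_i'$ are constant vectors. Every *read-once determinant* $\det(A_0+\sum_i x_iv_iv_i'^{\top})$ is a read-once Pfaffian up to sign.

**Theorem 2.** There is an absolute integer $c$ with the following property. For $N\ge4$ and $m\ge1$, put
$$L=\lceil\log_2(Nm)\rceil^c,\qquad D=N^{L(L+1)},\qquad R=\lfloor\log_2N\rfloor+1,\qquad u_i=\sum_{j=0}^{L-1}i^j\,N^{(L+1)(L-1-j)}.$$
Let $\Omega$ be any set of $D$ elements of a field $\mathbb F$. Then every nonzero linear combination of $m$ read-once Pfaffians in $x_1,\dots,x_N$ is nonzero at one of the points
$$x_i=\tau_1^{u_i}+\dots+\tau_R^{u_i}\quad(i\in[N]),\qquad \tau_1,\dots,\tau_R\in\Omega.$$

This hitting set has size $\exp((\log Nm)^{O(1)})$. To our knowledge, no quasi-polynomial hitting set was known even for a single read-once Pfaffian. The proof uses no circuit lower bounds. Its constants are very large, and we do not optimize them.

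### Outline

We define a class of *tame* polynomials by a rank condition. The class contains sums of read-once Pfaffians and is closed under shifts and initial forms (Section 2). Tameness limits the number of independent low-degree functions on the support (Section 3).

An entropy argument then shows that a large tame support contains close pairs (Section 4). We apply this at $O(\log\log N)$ scales. The conclusion is that a tame form of degree $s$ whose monomials are at least polylogarithmically far apart has at most $2^{s/2}$ monomials (Section 5). This lets one explicit shift halve the order of vanishing of any tame polynomial (Section 6).

Several ideas come from earlier work. The rank condition combines Kalorkoti's measure [Ka] with partial derivatives [NW]. Weights that exclude short differences appear in [FGT], and shifts that create low-degree monomials appear in [ASS]. Lemma 6 is in the spirit of the EXIT-function method in coding theory [RU]. The random sets in Section 5 resemble those in [ALWZ].

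### Notation

By extending the field, we assume that $\mathbb F$ is infinite. Throughout, $N\ge4$ and $\ell=\log_2(Nm)\ge2$. Unmarked logarithms are natural.

For $M\subseteq[N]$, write $x^M=\prod_{i\in M}x_i$, $\partial_M=\prod_{i\in M}\partial/\partial x_i$ and $w(M)=\sum_{i\in M}w_i$. The *support* of a multilinear polynomial $\sum_Mc_Mx^M$ is the family $\{M:c_M\ne0\}$. The *distance* between two sets is the size of their symmetric difference. We write $\binom K{\le k}=\sum_{j\le k}\binom Kj$.

## 2. Tame polynomials

Let $F$ be multilinear, let $T\subseteq[N]$, and let $d\ge0$ be an integer. Regard $F$ as a polynomial in the variables $x_T=(x_i)_{i\in T}$ over the field $\mathbb K=\mathbb F(x_i:i\notin T)$. Define
$$\operatorname{rk}_{T,d}(F)=\dim_{\mathbb K}\operatorname{span}_{\mathbb K}\{\partial_BF:\ B\subseteq[N]\setminus T,\ |B|\le d\}.$$
We call $F$ *$m$-tame* if
$$\operatorname{rk}_{T,d}(F)\le m\binom{2|T|}{\le2d}\qquad\text{for all }T\text{ and }d.$$
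Note that this bound does not depend on $N$.

**Lemma 3.** Every read-once Pfaffian $f$ is multilinear and $1$-tame.

*Proof.* Fix $T$. Let $U$ be the matrix with the $2|T|$ columns $v_i,v_i'$ for $i\in T$. For $I\subseteq T$, let $\hat I$ index the $2|I|$ columns belonging to $I$. For every invertible alternating matrix $A$,
$$\operatorname{Pf}\Big(A+\sum_{i\in T}x_i\,v_i\wedge v_i'\Big)=\operatorname{Pf}(A)\,\Psi(U^\top A^{-1}U),\qquad \Psi(Z)=\sum_{I\subseteq T}\pm x^I\operatorname{Pf}(Z[\hat I]),\tag{1}$$
with signs independent of $A$.

To see this, let $X$ be block diagonal with blocks $\left(\begin{smallmatrix}0&x_i\\-x_i&0\end{smallmatrix}\right)$. The two Schur complements of $\left(\begin{smallmatrix}A&U\\-U^\top&X^{-1}\end{smallmatrix}\right)$ give
$$\operatorname{Pf}(X^{-1})\operatorname{Pf}(A+UXU^\top)=\operatorname{Pf}(A)\operatorname{Pf}(X^{-1}+U^\top A^{-1}U).$$
Expanding the last Pfaffian in the variables $1/x_i$ gives (1). Taking $T=[N]$ and a generic $A$, and then specializing $A$, shows that $f$ is multilinear.

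Next we count the derivatives of $\Psi$ with respect to the entries $z_{jk}$, $j<k$, of a generic alternating matrix $Z$. In the exterior algebra on $\theta_1,\dots,\theta_{2|T|}$, put
$$E=\prod_{j<k}(1+z_{jk}\theta_j\theta_k)=\sum_{|J|\text{ even}}\operatorname{Pf}(Z[J])\,\theta_J.$$
The polynomial $\Psi(Z)$ is the image of $E$ under a linear map independent of $Z$. Differentiating $E$ in $z_{jk}$ multiplies it by $\theta_j\theta_k$. So every derivative of $E$ of order at most $d$ is $0$ or $\pm\theta_JE$ with $|J|\le2d$. Hence, up to sign, $\Psi$ has at most $\binom{2|T|}{\le2d}$ nonzero derivatives of order at most $d$.

Now suppose $f\ne0$. Translating $x_T$ by constants does not change $\operatorname{rk}_{T,d}(f)$, so we may assume $f|_{x_T=0}\neq0$. Then $A=A_0+\sum_{i\notin T}x_i\,v_i\wedge v_i'$ is invertible over $\mathbb K$. Apply the product and chain rules to (1). For $B\subseteq[N]\setminus T$ with $|B|\le d$, they express $\partial_Bf$ as a $\mathbb K$-linear combination of the derivatives just counted, evaluated at $U^\top A^{-1}U$. ∎

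For $w\in\mathbb Z^N$, the *$w$-initial form* of $F\neq0$ is the sum of its terms $c_Mx^M$ with $w(M)$ minimal.

**Lemma 4.** Let $F$ be $m$-tame.

1. A linear combination of $F$ and an $m'$-tame polynomial is $(m+m')$-tame.
2. The substitution $x_i\mapsto ax_i+b$, with $a,b\in\mathbb F$ and $a\ne0$, preserves $m$-tameness. So does the *flip* $F\mapsto x_iF|_{x_i\mapsto1/x_i}$.
3. Every initial form of $F$ is $m$-tame.
4. For $w\in\mathbb Z^N$ and $k\in\mathbb Z$, the sum of the terms of $F$ with $w(M)=k$ is $m(\|w\|_1+1)$-tame.

*Proof.* Part 1 is subadditivity of rank.

For part 2, first let $i\in T$. Then the operation is an invertible $\mathbb K$-linear map that commutes with the relevant derivatives. If $i\notin T$, the new polynomial is $g\,\iota(F)$, where $g\in\{1,x_i\}$ and $\iota$ is an automorphism of $\mathbb K$. Its derivative $\partial_B$ is a $\mathbb K$-linear combination of $\iota(\partial_BF)$ and $\iota(\partial_{B\setminus\{i\}}F)$. In neither case does the rank increase.

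For part 3, let $\mu$ be the minimum weight of a term. Then $\tau^{-\mu}F(\tau^{w_1}x_1,\dots,\tau^{w_N}x_N)$ is polynomial in $\tau$ and is $m$-tame for every $\tau\ne0$. The rank bounds say that certain minors vanish. These minors are polynomial in $\tau$, so they also vanish at $\tau=0$, where we obtain the initial form.

For part 4, the exponents of $\tau$ in $F(\tau^{w_1}x_1,\dots,\tau^{w_N}x_N)$ lie among $\|w\|_1+1$ consecutive integers. Interpolate in $\tau$ and apply parts 1 and 2. ∎

A family of sets is *$m$-tame* if it is the support of an $m$-tame polynomial. Replacing every member $M$ by $M\triangle Y$, for a fixed $Y$, is a sequence of flips and preserves this property.

A *subcube* is specified by requiring some coordinates to lie in $M$ and some others to lie outside $M$. A nonempty intersection of an $m$-tame family with a subcube is the support of an initial form, so it is $m$-tame.

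A *cell* of a family $\mathcal G$ is a nonempty intersection of $\mathcal G$ with a subcube and a set $\{M:w(M)=k\}$, where $w\in\mathbb Z^N$ and $\|w\|_1\le N^2$. We allow $w=0$. By Lemma 4, every cell of an $m$-tame family is $mN^3$-tame.

## 3. Low-degree functions on a tame family

For a family $\mathcal G$, let $\operatorname{HF}_d(\mathcal G)$ be the dimension of the $\mathbb F$-span of the functions $M\mapsto\mathbf 1[B\subseteq M]$ on $\mathcal G$ with $|B|\le d$. This is the Hilbert function of $\mathcal G$ viewed as a set of $0/1$ vectors.

The *$T$-class* of a member $M$ of a family $\mathcal F$ is $\{M'\in\mathcal F:M'\cap T=M\cap T\}$.

**Lemma 5.** Let $\mathcal F$ be $m$-tame, and let $\mathcal G\subseteq\mathcal F$ be nonempty. Suppose that the $T$-class in $\mathcal F$ of every member of $\mathcal G$ has size at most $X$. Then, for every $d\ge0$ and $0<z\le1$,
$$\log\operatorname{HF}_d(\mathcal G)\le\log(Xm)+3z|T|+2d\log(1/z).$$

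*Proof.* Let $F=\sum c_Mx^M$ be $m$-tame with support $\mathcal F$. Fix $j\le d$. Let $\phi(M)$ be the vector with entries $\mathbf 1[B\subseteq M]$, indexed by the sets $B\subseteq[N]\setminus T$ with $|B|\le j$.

Consider the matrix with these row indices and with columns indexed by $I\subseteq T$, whose entry is the coefficient of $x^I$ in $x^B\partial_BF\in\mathbb K[x_T]$. Its column $I$ is
$$\sum_{M\in\mathcal F:\ M\cap T=I}c_M\,x^{M\setminus T}\,\phi(M).$$
The matrix has rank at most $m\binom{2|T|}{\le2j}$. This remains true after evaluating it at any point of $\mathbb F^{[N]\setminus T}$.

Within one $T$-class, the monomials $x^{M\setminus T}$ are distinct. Since $\mathbb F$ is infinite, we can choose $\lfloor X\rfloor$ points such that, in every class of size at most $X$, the vectors of values of these monomials are linearly independent. Every $\phi(M)$ with $M\in\mathcal G$ is then a linear combination of columns of the $\lfloor X\rfloor$ evaluated matrices. So the functions $\mathbf 1[B\subseteq M]$ with $B\cap T=\emptyset$ and $|B|\le j$ span a space of dimension at most $Xm\binom{2|T|}{\le2j}$ on $\mathcal G$.

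Splitting a general $B$ into $B\cap T$ and $B\setminus T$ gives
$$\operatorname{HF}_d(\mathcal G)\le Xm\sum_{k=0}^d\binom{|T|}k\binom{2|T|}{\le2(d-k)}\le Xm\binom{3|T|}{\le2d}\le Xm\,z^{-2d}(1+z)^{3|T|}.\qquad∎$$

## 4. Large tame families contain close pairs

We will repeatedly pass from a family to a cell. Each step keeps a constant fraction of the entropy and reduces a measure of how spread out the family is. The cell is chosen at random, so that a rare property of members stays rare.

### 4.1 Observations and information sets

Let $H$ denote Shannon entropy and $h$ the binary entropy function. Let $M$ be a uniformly random member of a family $\mathcal G$. Write $M_i=\mathbf 1[i\in M]$ and $M_A=M\cap A$. Define
$$r=\log|\mathcal G|,\qquad S=\sum_iH(M_i),\qquad \nu=\#\{i:M_i\text{ is not constant}\},\qquad Q=\nu/S.$$
Then $r\le S\le\nu\le N$.

An *observation* is a finitely valued random variable $O$, jointly distributed with $M$, such that $M$ given $O=o$ is uniform on a cell $\mathcal G_o$. Write $r',S',\nu'$ for the parameters of the random cell $\mathcal G_O$. Then
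$$r'\le r,\qquad\nu'\le\nu,\qquad\mathbb E\,r'=H(M\mid O),\qquad\mathbb E\,S'\le S.$$
Adaptively revealing further coordinates of $M$ turns an observation into another observation.

In Lemmas 6–8 we assume that $\mathcal G$ is $m$-tame and that
$$r\ge C\log(Nm),\tag{2}$$
where the constant $C$ is sufficiently large in terms of the other constants in those lemmas. In particular, $1\le Q\le N$.

For $0<\eta\le1/2$, an *$\eta$-information set* is a set $A$ of nonconstant coordinates with
$$|A|\le2Qr,\qquad\sum_{i\in A}H(M_i)\le(1+\eta)r,\qquad H(M\mid M_A)\le\eta r.$$
The last condition implies $\sum_{i\in A}H(M_i)\ge r/2$.

**Lemma 6.** Let $\eta_0=\eta/7$. Either $\mathcal G$ has an $\eta$-information set, or some observation satisfies $r'\ge\eta_0r$ and $S'\le(1-\eta_0)S$ with probability at least $\eta_0$.

*Proof.* Let $K=\lceil Qr\rceil$, so $K\le\min(N,2Qr)$. Reveal $M$ at $K$ independent uniformly random nonconstant coordinates, one at a time. Let $r_k,S_k$ be the parameters of the family of members consistent with the first $k$ answers.

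Put $\xi_k=r_{k-1}-r_k$. This is minus the logarithm of the conditional probability of the $k$th answer. Its expectation given the past is therefore $S_{k-1}/\nu$.

For $0<q\le1$, separating the cases $q\ge N^{-2}$ and $q<N^{-2}$ gives
$$q\log^2(1/q)\le2(\log N)\,q\log(1/q)+3/N.$$
Hence $\mathbb E\xi_k^2\le2(\log N)\,\mathbb E\xi_k+6/N$. Since $\sum_k\xi_k\le r$, the sum of martingale differences $Z=\sum_{k=1}^K(\xi_k-S_{k-1}/\nu)$ satisfies $\mathbb EZ^2\le2r\log N+6$. By (2), $\mathbb E|Z|\le\eta_0r$.

Let $\mathcal E$ be the event that $r_k\ge\eta_0r$ and $S_k\le(1-\eta_0)S$ for some $k\le K$. If $\Pr(\mathcal E)\ge\eta_0$, stop at the first such $k$, or at $K$ if there is none. This is the required observation.

Suppose instead that $\Pr(\mathcal E)<\eta_0$. Outside $\mathcal E$, either $r_K<\eta_0r$ or all $S_k$ exceed $(1-\eta_0)S$. In the latter case,
$$r_K\le r-Z-(1-\eta_0)K/Q\le\eta_0r+|Z|.$$
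Thus $\mathbb E\,r_K\le3\eta_0r$.

Let $A$ be the set of sampled coordinates. On average over $A$, we have $H(M\mid M_A)\le3\eta_0r$ and $\sum_{i\in A}H(M_i)\le K/Q\le r+1$. So for some $A$,
$$H(M\mid M_A)+\Big(\sum_{i\in A}H(M_i)-H(M_A)\Big)=2H(M\mid M_A)+\sum_{i\in A}H(M_i)-r\le6\eta_0r+1\le\eta r.$$
Both summands on the left are nonnegative, so $A$ is an $\eta$-information set. ∎

We record two facts about an $\eta$-information set $A$. First, suppose $Y=(Y_i)_{i\in A}$ is obtained by sending the bits $M_i$ through independent noisy channels. Then $I(M;Y)\le\sum_{i\in A}I(M_i;Y_i)$, so
$$H(M\mid Y)\ge\sum_{i\in A}H(M_i\mid Y_i)-\eta r.\tag{3}$$
Second, for an observation $O$, let $g$ be the average over the members of $\mathcal G_O$ of the logarithm of the size of their $A$-class in $\mathcal G_O$. Then
$$\mathbb E\,g=H(M\mid M_A,O)\le\eta r.\tag{4}$$

We will also use that a random variable bounded above by $r$, with mean at least $2pr$, is at least $pr$ with probability at least $p$.

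### 4.2 The dense case

Put $Q_0=e^{1600}$.

**Lemma 7.** There is an absolute constant $\eta>0$ with the following property. If $Q\le Q_0$ and $\mathcal G$ has an $\eta$-information set $A$, then some observation satisfies $r'\ge\eta r$ and $S'\le S/2$ with probability at least $\eta$.

*Proof.* Define $\varepsilon,q_0\in(0,1/2)$ by $h(\varepsilon)=1/(2Q_0)$ and $h(q_0)=1/(8Q_0)$. Put
$$z=\varepsilon/100,\qquad\Lambda=40\log(1/z),\qquad p=q_0\,e^{-8\Lambda Q_0-12},\qquad\eta=\frac p{2(\Lambda+1)}.$$

*Step 1: a noisy observation.* Obtain $Y$ by flipping each bit of $M$ on $A$ independently with probability $p$, and let $d$ be the number of flipped bits. Given $O=(Y,d)$, the set $M$ is uniform on the members whose restriction to $A$ has distance exactly $d$ from $Y$. So $O$ is an observation.

Since $|A|\le2Q_0r$ and $\sum_{i\in A}H(M_i)\ge r/2$, at least $r/4$ coordinates of $A$ have $H(M_i)\ge h(q_0)$. For each of them, concavity of $h$ gives $H(Y_i)\le H(M_i)+p\log(1/q_0)$. Therefore
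$$H(M_i\mid Y_i)=H(M_i)+h(p)-H(Y_i)\ge p\log(q_0/p).$$
By (3), $H(M\mid Y)\ge(2\Lambda Q_0+3)pr-\eta r$. Also, $\mathbb Ed\le2Q_0pr$, and $d$ takes at most $N+1$ values. With (4) and (2), this gives
$$\mathbb E[r'-\Lambda d-\Lambda g]\ge3pr-(\Lambda+1)\eta r-\log(N+1)\ge2pr.$$
So with probability at least $p$, the cell $\mathcal C=\mathcal G_O$ and the number $\rho=\log|\mathcal C|$ satisfy
$$\rho\ge pr,\qquad d\le\rho/\Lambda,\qquad g\le\rho/40.$$
Fix such an outcome.

*Step 2: classes of small diameter.* Sample $\lceil3\rho/\varepsilon\rceil$ of the $\nu$ nonconstant coordinates of $\mathcal G$ independently and uniformly. Two members at distance more than $\varepsilon\nu$ agree on the sample with probability at most $e^{-3\rho}$. There are at most $e^{2\rho}$ pairs in $\mathcal C$. Hence there is a set $T$ with $|T|\le4\rho/\varepsilon$ such that every $T$-class of $\mathcal C$ has diameter at most $\varepsilon\nu$.

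Compare a random member of such a class with a fixed member. By concavity of $h$, the sum of the coordinate entropies of the class is at most $\nu h(\varepsilon)\le S/2$.

*Step 3: many members lie in large classes.* Let $\mathcal C_0$ consist of the members whose $T$-class in $\mathcal C$ has size at most $e^{\rho/2}$ and whose $A$-class in $\mathcal C$ has size at most $e^{\rho/10}$.

On $\mathcal C$, the indicator of an $A$-class is a polynomial of degree at most $d$: it suffices to check the $d$ positions in which the class differs from $Y$. So $\mathcal C_0$ meets at most $\operatorname{HF}_d(\mathcal C_0)$ different $A$-classes. If $\mathcal C_0$ is nonempty, Lemma 5 applied to $\mathcal C$ gives
$$\log\operatorname{HF}_d(\mathcal C_0)\le0.5\rho+\log(mN^3)+0.12\rho+0.05\rho\le0.7\rho.$$
Thus $|\mathcal C_0|\le e^{0.8\rho}\le|\mathcal C|/4$.

By Markov's inequality, at most a quarter of the members of $\mathcal C$ have an $A$-class larger than $e^{\rho/10}$. So at least half have a $T$-class larger than $e^{\rho/2}$. Now reveal $M_T$ as well. With total probability at least $p/2$, the resulting cell has $r'\ge pr/2$ and $S'\le S/2$. ∎

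### 4.3 The sparse case

**Lemma 8.** Let $\eta=10^{-4}$. If $Q\ge Q_0$ and $\mathcal G$ has an $\eta$-information set $A$, then some observation satisfies
$$r'\ge\eta r,\qquad S'\le1600S,\qquad\nu'\le SQ^{0.95}$$
with probability at least $\eta$.

*Proof.* Flip coordinates so that $p_i=\Pr(i\in M)\le1/2$ for all $i$. This preserves cells and the parameters $r,S,\nu$. For $0<p\le1/2$ we have $p\le h(p)\le2p\log(1/p)$. Hence $\mathbb E|M|\le S$ and $\sum_{i\in A}p_i\le2r$.

*Step 1: a noisy observation.* For $i\in A$, put $w_i=\lfloor0.9\log_2(1/p_i)\rfloor$ and $\beta_i=2^{-w_i}$. Then $w_i\le N$ and $p_i^{0.9}\le\beta_i\le2p_i^{0.9}$.

Let $Y\subseteq A$ contain $M_A$, and let it contain each other $i\in A$ independently with probability $\beta_i$. As a function of $M$, the probability of a given $Y$ is proportional to $\mathbf 1[M_A\subseteq Y]\,2^{w(M_A)}$. So $O=(Y,w(M_A))$ is an observation.

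The contribution of the event $i\in M$ to the conditional entropy gives
$$H(M_i\mid Y_i)\ge p_i\log\frac{\Pr(i\in Y)}{p_i}\ge0.1\,p_i\log(1/p_i)\ge H(M_i)/20.$$
By (3), (4) and (2),
$$\mathbb E[r'-20g]\ge r/40-21\eta r-\log(N^2+1)\ge r/50.$$
So $r'-20g\ge r/100$ with probability at least $1/100$. Hölder's inequality gives
$$\mathbb E|Y|\le3\sum_{i\in A}p_i^{0.9}\le3(2Qr)^{0.1}(2r)^{0.9}=6Q^{0.1}r.$$
Apply Markov's inequality twice, with failure probability $1/400$ each time. With probability at least $1/200$, the cell $\mathcal C=\mathcal G_O$ and the number $\rho=\log|\mathcal C|$ satisfy
$$\rho\ge r/100,\qquad g\le\rho/20,\qquad|Y|\le2400\,Q^{0.1}r,\qquad\mathbb E\big[\,|M|\ \big|\ O\,\big]\le400S.$$
Fix such an outcome.

*Step 2: the Hilbert function.* In $\mathcal C$, the $A$-classes and the $Y$-classes coincide. Let $\mathcal C_0$ consist of the members of size at most $1600S$ whose $Y$-class has size at most $e^{\rho/5}$. By Markov's inequality, $|\mathcal C_0|\ge|\mathcal C|/2$.

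Apply Lemma 5 to $\mathcal C$ with $T=Y$, $d=\lceil\rho/\log Q\rceil$ and $z=Q^{-0.15}$. Since $Q_0\le Q\le N$,
$$\log\operatorname{HF}_d(\mathcal C_0)\le0.2\rho+\log(mN^3)+720000\,Q^{-0.05}\rho+0.3(\rho+\log Q)\le0.6\rho.$$

*Step 3: a decision tree.* Put $\theta=Q^{-0.9}$. Build a decision tree as follows. At a node reached by fewer than $d$ "yes" answers, consider the members of $\mathcal C_0$ that reach it. If some coordinate $i$ lies in a positive fraction less than $\theta$ of them, ask whether $i\in M$. All other nodes are leaves. Every leaf is reached by a member of $\mathcal C_0$.

For a leaf $v$, let $B_v$ be the set of coordinates answered "yes", and choose $M^v\in\mathcal C_0$ reaching $v$. Order the leaves so that "no" branches come first. Then $B_v\subseteq M^v$, while $B_v\not\subseteq M^{v'}$ whenever $v'$ precedes $v$. The functions $\mathbf 1[B_v\subseteq M]$ are therefore linearly independent on $\mathcal C_0$. So there are at most $e^{0.6\rho}$ leaves.

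Call a leaf *large* if at least $e^{\rho/5}$ members of $\mathcal C_0$ reach it. The other leaves account for at most $e^{0.8\rho}$ members of $\mathcal C_0$. So at least $|\mathcal C|/4$ members of $\mathcal C_0$ reach large leaves.

A leaf with $d$ "yes" answers is reached by at most $\theta^de^\rho\le e^{0.1\rho}$ members of $\mathcal C_0$, so it is not large. For a large leaf $v$, let $U_v$ be the union of the members of $\mathcal C_0$ that reach it. Since the tree stopped at $v$, every coordinate of $U_v$ lies in at least a $\theta$ fraction of these members. Hence
$$|U_v|\le1600S/\theta\le SQ^{0.95}.$$

Refine the observation by running the tree on $M$ and, at a large leaf $v$, revealing all coordinates outside $U_v$. If $M\in\mathcal C_0$ reaches a large leaf, the resulting cell has $r'\ge\rho/5\ge r/500$ and $\nu'\le SQ^{0.95}$. This has total probability at least $1/800$. Finally, $\Pr(S'>1600S)\le1/1600$, so all three conclusions hold with probability at least $1/1600$. ∎

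### 4.4 Iteration

**Proposition 9.** There is an absolute constant $\alpha\ge1$ with the following property. Let $\mathcal G$ be a nonempty $m$-tame family of $s$-element sets, and let $4\le b\le s$. Call a member *crowded* if another member lies within distance $b$ of it. If at most an $N^{-\alpha}$ fraction of the members are crowded, then
$$\log|\mathcal G|\le(\ell s/b)^\alpha.$$

*Proof.* For $0<S\le\nu$, define the potential
$$\Phi(S,\nu)=S\,\big(400+\log(\nu/S)\big)^{200}.$$
It is increasing in $\nu$, and $\partial\log\Phi/\partial\log S\ge1/2$. So the successful outcomes in Lemmas 6 and 7 reduce $\Phi$ by a constant factor. For a successful outcome in Lemma 8, we have $\log Q\ge1600$, and so
$$\Phi(S',\nu')\le1600S\,(400+0.95\log Q)^{200}\le1600\cdot0.96^{200}\,\Phi(S,\nu)\le\Phi(S,\nu)/2.$$

Apply Lemma 6 with the smaller of the two constants $\eta$ from Lemmas 7 and 8. We obtain an absolute $\delta>0$ such that every $m$-tame family satisfying (2) has an observation for which, with probability at least $\delta$,
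$$r'\ge\delta r\qquad\text{and}\qquad\Phi(S',\nu')\le(1-\delta)\,\Phi(S,\nu).\tag{5}$$

Mark the crowded members of the original family. Under any observation, the expected fraction of marked members in the cell equals their fraction beforehand. So some cell satisfies (5) and increases this fraction by a factor of at most $1/\delta$.

Suppose that $r>(\ell s/b)^\alpha$. Concavity of $h$ gives $1\le S\le Nh(s/N)\le s\log(eN)$. The initial potential is therefore at most $\Phi^*=s(400+\log N)^{201}$. Let $J$ be the least integer with $(1-\delta)^J\Phi^*<b/4$. Then
$$J=O(\log(\ell s/b))\qquad\text{and}\qquad J=O(\log N),$$
with constants independent of $\alpha$. For a sufficiently large absolute $\alpha$, it follows that
$$\delta^Jr\ge C\log(N^{3J+1}m)\qquad\text{and}\qquad\delta^{-J}N^{-\alpha}\le1/2.$$

After $j$ steps the family is $mN^{3j}$-tame. By the first inequality, condition (2) holds throughout, so we can make $J$ steps. The final family $\mathcal G_J$ has at least two members, at most half of them are marked, and its potential is less than $b/4$.

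Take two independent uniform members of $\mathcal G_J$. With probability at least $1/4$, the first is unmarked and the second is different from it. Their expected distance is thus at least $b/4$.

On the other hand, let $p_i$ be the coordinate probabilities in $\mathcal G_J$. The expected distance equals $\sum_i2p_i(1-p_i)\le\sum_ih(p_i)$, which is at most the potential. This is a contradiction. ∎

## 5. Polylogarithmic distance forces few members

**Theorem 10.** There is an absolute integer $c$ with the following property. Let $\mathcal F$ be an $m$-tame family whose distinct members have distance at least $\ell^c$. Then, for every $Y\subseteq[N]$ and every $s$, at most $2^{s/2}$ members have distance exactly $s$ from $Y$.

*Proof.* Put $\gamma=1/(2\alpha)$, $b_0=\ell^c/3$ and $b_{j+1}=b_j^{1+\gamma}$. We take $c\ge4$, so $b_0\ge4$.

Let $J$ be the least index with $b_J\ge N$. Then $J\le1+\log(\log_2N)/\log(1+\gamma)$. Hence $5^J\le\ell^{\alpha'}$ for an absolute constant $\alpha'$ that does not depend on $c$. Put $\lambda_j=5^j\ell^{-\alpha'}/3$. Choose $c$ large enough that, for all $N$ and $m$,
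$$Ne^{-\lambda_0\ell^c}\le N^{-\alpha}/3\qquad\text{and}\qquad\lambda_0\sqrt{b_0}\ge(3\ell)^\alpha+\log3.\tag{6}$$

We prove the following statement by induction on $j\le J$:

> For every $Y$ and every $s\le b_j$, at most $e^{\lambda_js}$ members of $\mathcal F$ have distance $s$ from $Y$.

This suffices, because $\lambda_J\le1/3<(\log2)/2$. For $j=0$ there is at most one such member, by the triangle inequality.

Assume the statement for $j$, and write $b=b_j$ and $\lambda=\lambda_j$. Let $b<s\le b^{1+\gamma}$. Flip coordinates so that $Y=\emptyset$. The family $\mathcal N$ of members of size $s$ is $mN^2$-tame, and we may assume that it is nonempty.

Choose $M\in\mathcal N$ uniformly. Let $V$ contain $M$, and let it contain every other coordinate independently with probability $q=e^{-4\lambda}$. All members of $\mathcal N$ have the same size. So, given $V$, the set $M$ is uniform on
$$\mathcal N_V=\{M'\in\mathcal N:M'\subseteq V\}.$$
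This family is also $mN^2$-tame.

A member of $\mathcal N$ at distance $k$ from $M$ has $k/2$ elements outside $M$. It therefore lies in $\mathcal N_V$ with probability $e^{-2\lambda k}$. Apply the induction hypothesis with centre $M$. The expected fraction of crowded members of $\mathcal N_V$ is at most
$$\sum_{\ell^c\le k\le b}e^{\lambda k}e^{-2\lambda k}\le Ne^{-\lambda\ell^c}\le N^{-\alpha}/3.$$

Moreover, for each $V_0\subseteq[N]$,
$$\Pr(V=V_0)=\frac{|\mathcal N_{V_0}|}{|\mathcal N|}\,q^{|V_0|-s}(1-q)^{N-|V_0|}.$$
Summing over $V_0$ gives $\mathbb E[1/|\mathcal N_V|]\le q^{-s}/|\mathcal N|$.

By Markov's inequality, there is a $V$ such that $|\mathcal N_V|\ge q^s|\mathcal N|/3$ and at most an $N^{-\alpha}$ fraction of $\mathcal N_V$ is crowded. Apply Proposition 9 to $\mathcal N_V$, using $\log_2(N\cdot mN^2)\le3\ell$ and $(s/b)^\alpha\le\sqrt b$. Together with (6), it gives
$$\log|\mathcal N|\le4\lambda s+\log3+(3\ell)^\alpha\sqrt b\le4\lambda s+\lambda_0b\le5\lambda s.$$
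This completes the induction. ∎

## 6. The hitting set

For a nonzero multilinear $F$ and a point $y\in\mathbb F^N$, let
$$\operatorname{ord}_y(F)=\min\{|B|:\partial_BF(y)\ne0\}.$$
This is the least degree of a term of $F(y+x)$. It is zero exactly when $F(y)\ne0$. Let $\mathbf 1=(1,\dots,1)$. The next lemma is known (see [Fo, GKST]), and we include its short proof.

**Lemma 11.** A nonzero multilinear polynomial $P$ with $t$ terms has $\operatorname{ord}_{\mathbf 1}(P)\le\log_2t$.

*Proof.* Use induction on the number of variables. The claim is clear for constants. Write $P=P_0+x_iP_1$, where $P_0$ and $P_1$ do not involve $x_i$. If one of them is zero, apply induction to the other.

Otherwise one of them has at most $t/2$ terms. So there is a set $B\not\ni i$ with $|B|\le\log_2t-1$ for which $\partial_BP_0(\mathbf 1)$ and $\partial_BP_1(\mathbf 1)$ are not both zero. Then
$$\partial_BP(\mathbf 1)=\partial_BP_0(\mathbf 1)+\partial_BP_1(\mathbf 1)\qquad\text{and}\qquad\partial_{B\cup\{i\}}P(\mathbf 1)=\partial_BP_1(\mathbf 1)$$
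are not both zero. ∎

**Proof of Theorem 2.** Take $c$ from Theorem 10. By Lemmas 3 and 4, it suffices to treat a nonzero $m$-tame polynomial $F$.

In base $N^{L+1}$, the digits of $u(M)$ are the power sums $\sum_{i\in M}i^j$ for $0\le j<L$. The most significant digit is $|M|$. This has three consequences:

- $u(M)<D$ for every $M$.
- If $|M|<|M'|$, then $u(M)<u(M')$.
- If $M\ne M'$ and $u(M)=u(M')$, then $|M\triangle M'|>L$. Indeed, any set of at most $L$ of the vectors $(1,i,\dots,i^{L-1})$ is linearly independent over $\mathbb Q$.

Write $\tau^u=(\tau^{u_1},\dots,\tau^{u_N})$. We claim that for every $y\in\mathbb F^N$ there is a $\tau\in\Omega$ with
$$\operatorname{ord}_{y+\tau^u}(F)\le\tfrac12\operatorname{ord}_y(F).\tag{7}$$

Put $s=\operatorname{ord}_y(F)$ and $G(x)=F(y+x)$. Let $P$ be the $u$-initial form of $G$, and let $\mu$ be the weight of its terms. By Lemma 4, $P$ is $m$-tame. Its support consists of $s$-element sets at pairwise distance more than $L$. By Theorem 10, $P$ has at most $2^{s/2}$ terms. By Lemma 11, $\partial_BP(\mathbf 1)\ne0$ for some $B$ with $|B|\le s/2$.

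The univariate polynomial $(\partial_BG)(\tau^u)$ has degree less than $D$. Its coefficient of $\tau^{\mu-u(B)}$ is $\partial_BP(\mathbf 1)\ne0$. So it is nonzero at some $\tau\in\Omega$, which proves (7).

Start at $y=0$, where the order is at most $N$, and apply (7) $R$ times. The order is then at most $N/2^R<1$. Hence $F(\tau_1^u+\dots+\tau_R^u)\ne0$. ∎

## 7. Algorithms

**Proof of Theorem 1.** We may assume that $n$ is even. Give each edge a variable, adding unused variables if necessary so that $N\ge4$.

The Pfaffian $f$ of the Tutte matrix is a read-once Pfaffian: the edge $i=\{a,b\}$ contributes $x_i\,\mathbf e_a\wedge\mathbf e_b$. It equals $\sum_M\pm x^M$, summed over the perfect matchings $M$. Let $F$ be the coefficient of $t^k$ in $f(t^{w_1}x_1,\dots,t^{w_N}x_N)$. Then $F\ne0$ if and only if there is a perfect matching of weight $k$. By interpolation, $F$ is a linear combination of $m=NW+1$ read-once Pfaffians over $\mathbb Q$.

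Apply Theorem 2 with $\Omega=\{1,\dots,D\}$. There are at most $D^R$ points, and their coordinates have $O(D\log D)$ bits. Both quantities are $\exp((\log nW)^{O(1)})$.

Evaluating $F$ at one point amounts to computing one Pfaffian over $\mathbb Z[t]$. By [MSV], the Pfaffian has a uniform division-free algebraic branching program of polynomial size, so it can be computed as an iterated matrix product. Thus the points and all the values can be computed in parallel within the stated size and depth. Accept if some value is nonzero.

To find a matching, go through the edges in turn and delete an edge whenever the answer remains "yes" without it. The remaining edges form a perfect matching of weight $k$. ∎

**Corollary 12.** For polynomially bounded integer weights, the following problems can be solved in deterministic quasi-polynomial time, and their decision versions are in quasi-NC.

1. Find a perfect matching with prescribed values of polylogarithmically many weight functions. In particular, find a maximum-weight perfect matching among those with exactly $k$ red edges.
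2. Find a parity base of a linear matroid, or a common base of two linear matroids, of prescribed weight. The matroids are given by matrices over $\mathbb Q$ or over a fixed finite field.
3. In either preference model of [CKTY], test whether a given matching is popular among the matchings of weight at least $k$, and find one that defeats it if it is not.

*Proof.* For part 1, all perfect matchings have the same size, so we may make the weights nonnegative by adding constants. Encode the weight functions as the digits of one weight function of quasi-polynomial magnitude, and apply Theorem 1. To optimize, try all values.

For part 2, the support of $\operatorname{Pf}(\sum_ix_i\,v_i\wedge v_i')$ is the family of parity bases of the pairs $(v_i,v_i')$ [Lo]. For representations of full row rank and equal rank, the support of $\det(\sum_ix_iv_iv_i'^\top)$ is the family of common bases, by the Cauchy–Binet formula. The proof of Theorem 1 applies to both polynomials. Over a finite field, adjoin an indeterminate $\zeta$ and take $\Omega=\{\zeta,\dots,\zeta^D\}$.

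For part 3, fix the given matching $M$. Each agent's vote between $M$ and another matching $M'$ depends only on that agent's edge in $M'$. So the vote margin is a constant plus a sum of bounded integer weights over the edges of $M'$. Add a disjoint copy of the graph, join every vertex to its copy, and give all new edges zero in both weight functions. The perfect matchings of the new graph restrict to exactly the matchings of the old one. Now apply part 1 to every pair of values of weight and vote margin. ∎

**What remains open.** We do not prove that Exact Matching is in P. Our search algorithm is sequential, and the bounds are not quasi-polynomial for exponentially large weights. We also do not settle the complexity of deciding whether a popular near-maximum-weight matching exists in the one-sided model.
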